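# Fundamental groups of Milnor fibers and a question of Zariski

Claude

*Autonomous unpublished manuscript*

## Introduction

The Milnor fiber of an isolated hypersurface singularity is a bouquet of spheres [19]. A central problem for non-isolated singularities is to find what replaces this theorem. The answer is still a bouquet for Siersma's line singularities [23], for the $D(q,p)$ singularities, whose Milnor fiber Gaffney showed to be a single sphere [11], and for germs of finite extended codimension along a three-dimensional isolated complete intersection [10]. In the opposite direction, Fernández de Bobadilla [9] realized the complement of any analytic germ as a Milnor fiber, and this has produced highly connected non-formal Milnor fibers ([14], [24]). That construction creates no new fundamental groups, since it only returns those of hypersurface complements.

This paper is about the fundamental group. By the theorem of Hamm and Lê [12], it suffices to consider surfaces in $\mathbf C^3$. If the surface has only transversal nodes away from the origin, the group is abelian, by a theorem of Lê and Saito [17]. We allow one more transversal type, the ordinary cusp, and prove two results.

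First, **every finitely presented group embeds in the fundamental group of the Milnor fiber of such a surface** (Theorem 3.4). One polynomial in three variables works for all groups at once. This determines exactly which finitely generated groups occur as subgroups of fundamental groups of Milnor fibers, and it gives a Milnor fiber with unsolvable word problem.

Second, for homogeneous germs the Milnor fiber is a finite cover of the complement of a plane curve $C$. Zariski asked whether $\pi_1(\mathbf P^2-C)$ is always residually finite ([27], Chapter VIII). To our knowledge this has remained open. Toledo [25] found smooth projective varieties whose groups are not residually finite, and Kulikova [16] found counterexamples among pseudoholomorphic plane curves. We show that **Zariski's question has a negative answer, already for an irreducible curve of degree 28 with only nodes and cusps** (Theorem 2.2).

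Both proofs start from a discriminant and use a change of variables which makes a chosen loop central. For the plane curve we combine this with Deligne's theorem on the symplectic group [5]; central extensions of this kind also underlie Toledo's examples. For the embedding theorem we start from the result of Kapovich and Kollár [15] that every finitely presented group is the fundamental group of the link of an isolated threefold singularity. Such a singularity is not a hypersurface unless the group is trivial, and the work lies in transferring the group to a hypersurface complement. We do not obtain homogeneous germs in this way, and we leave open whether a plane curve group can have unsolvable word problem.

## 1. Making a loop central

We often use the following standard fact. If $Z$ is a proper closed analytic subset of a connected complex manifold $M$, then $\pi_1(M-Z)\to\pi_1(M)$ is onto. Its kernel is normally generated by one meridian for each component of $Z$ of codimension one.

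If $\gamma$ is an element of a group $\Pi$, then $[\gamma,\Pi]$ denotes the normal subgroup generated by the commutators $[\gamma,g]$.

Let $D(b,x)$ be a reduced polynomial on $\mathbf C^r\times\mathbf C^N$, and let $B\subset\mathbf C^r$ be an open ball. We allow $r=0$. Given integers $m_i\ge0$, write
$$D(b,\ell^{m_1}a_1,\dots,\ell^{m_N}a_N)=\ell^eD'(b,\ell,a),\qquad \ell\nmid D'.$$
Let $U\subset B\times\mathbf C^N$ and $U'\subset B\times\mathbf C^{N+1}$ be the complements of the zero sets of $D$ and $D'$. Choose $(b,a)$ with $b\in B$ and $D'(b,0,a)\ne0$. Let $\gamma\in\pi_1(U)$ be the loop traced by $(b,\ell^{m_1}a_1,\dots,\ell^{m_N}a_N)$ as $\ell$ runs around a small circle about $0$.

**Lemma (1.1)** *The polynomial $D'$ is reduced, and $\pi_1(U')\cong\pi_1(U)/[\gamma,\pi_1(U)]$.*

**Proof.** Where $\ell\neq0$, the substitution is a change of coordinates. Hence $D'$ is reduced, and $U'-\{\ell=0\}\cong\mathbf C^*\times U$. This space has fundamental group $\langle t\rangle\times\pi_1(U)$.

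The divisor $U'\cap\{\ell=0\}$ is nonempty and irreducible, and its meridian is $t\gamma$. Setting $t=\gamma^{-1}$ eliminates $t$ and turns the relations $[t,g]=1$ into $[\gamma,g]=1$. ∎

The use of birational maps to produce central extensions of plane curve groups is known; see Uludağ [26], who builds on examples of Degtyarev and Artal Bartolo.

Call a reduced hypersurface, or its equation, *cuspidal* if, outside an analytic set of codimension three in the ambient space, it is smooth or locally the product of a manifold with a plane node or ordinary cusp. For a germ in $\mathbf C^3$, this means that there are only transversal nodes and cusps away from the origin. The *local group* of a germ is the fundamental group of the complement of its zero set in a small ball.

**Lemma (1.2)** *Let $g:(\mathbf C^N,0)\to(\mathbf C,0)$, $N\ge3$, be cuspidal, with local group $\Gamma$, and suppose $\Gamma/[\Gamma,\Gamma]\cong\mathbf Z$. Let $f$ be the restriction of $g$ to a general linear subspace of dimension three. Then $f$ is an irreducible cuspidal germ, and its Milnor fiber has fundamental group $[\Gamma,\Gamma]$.*

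**Proof.** The germ $f$ is reduced and cuspidal by Bertini's theorem. Hamm and Lê [12] proved that, in four or more variables, restriction to a general hyperplane through the origin does not change the local group. So $f$ has local group $\Gamma$.

The abelianization of the local group is free on the irreducible components, so $f$ is irreducible. By the Milnor fibration, the group of the Milnor fiber is the kernel of $f_*:\Gamma\to\mathbf Z$, which is $[\Gamma,\Gamma]$. ∎

## 2. A plane curve whose group is not residually finite

Let $\widetilde{Sp}$ be the inverse image of $Sp_4(\mathbf Z)$ in the universal cover of $Sp_4(\mathbf R)$. There is a central extension
$$1\to\mathbf Z\to\widetilde{Sp}\to Sp_4(\mathbf Z)\to1.$$
Deligne [5] proved that every subgroup of finite index in $\widetilde{Sp}$ contains $2\mathbf Z$. So no subgroup of finite index is residually finite.

Let $B_5$ be the braid group, with generators $\sigma_1,\dots,\sigma_4$. Put
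$$\gamma=(\sigma_1\sigma_2)^6,\qquad \zeta=(\sigma_1\sigma_2\sigma_3\sigma_4)^5.$$
Thus $\gamma$ gives two full turns to three strands, and $\zeta$ generates the center.

**Lemma (2.1)** *Let $\Gamma=B_5/[\gamma,B_5]$. Then $[\Gamma,\Gamma]$ is isomorphic to a subgroup of finite index in $\widetilde{Sp}$.*

**Proof.** We use three classical facts; see [8]. Let $M_2$ and $M_{0,6}$ be the mapping class groups of a closed surface of genus two and of a sphere with six marked points.

(i) The quotient of $M_2$ by the hyperelliptic involution is $M_{0,6}$ [4].

(ii) The map $M_2\to Sp_4(\mathbf Z)$ is onto, and its kernel is generated by Dehn twists about separating curves [21].

(iii) The stabilizer of the sixth point in $M_{0,6}$ is $B_5/\langle\zeta\rangle$.

By (i) and (ii), there is a surjection $M_{0,6}\to PSp_4(\mathbf Z)$. Its kernel is generated by the squares of the twists about curves with three marked points on each side. The element $\gamma$ is one of these squares. The stabilizer of the sixth point contains all of them and conjugates them transitively.

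Hence, if $A\subset\Gamma$ is the central subgroup generated by $\gamma$ and $\zeta$, then $\Gamma/A$ is a subgroup of index six in $PSp_4(\mathbf Z)$.

This map comes from the representation of $B_5$ which sends each $\sigma_i$ to a symplectic transvection $\exp N_i$, with $N_i$ nilpotent. Define $\rho(\sigma_i)\in\widetilde{Sp}$ by taking the exponential of $N_i$ in the universal cover. Each braid relation can be written as $w\sigma_iw^{-1}=\sigma_j$. It gives $\mathrm{Ad}(w)N_i=N_j$, so it also holds in the universal cover. Since $\rho(\gamma)$ is central, we get a homomorphism $\rho:\Gamma\to\widetilde{Sp}$.

The group $\Gamma'=[\Gamma,\Gamma]$ is the kernel of the exponent sum, which is $12$ on $\gamma$ and $20$ on $\zeta$. So $\Gamma'A$ has finite index in $\Gamma$, and $\Gamma'\cap A$ is generated by $c=\gamma^5\zeta^{-3}$. In particular, $\rho(\Gamma')$ maps onto a subgroup of finite index in $Sp_4(\mathbf Z)$.

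Suppose $\rho(c)$ had finite order. Since $\rho(\Gamma')\cap\mathbf Z\subset\langle\rho(c)\rangle$, this intersection would be trivial, and $\rho(\Gamma')$ would embed in $Sp_4(\mathbf Z)$. Then $\rho(\Gamma')\times\mathbf Z$ would be a residually finite subgroup of finite index in $\widetilde{Sp}$, contrary to Deligne's theorem.

So $\rho(c)$ has infinite order. It follows that $\rho$ is injective on $\Gamma'$ and that $\rho(\Gamma')$ has finite index. ∎

Now let
$$p(z)=z^5+a_1z^4+a_2z^3+\ell^2a_3z^2+\ell^4a_4z+\ell^6a_5,\qquad D'(\ell,a)=\ell^{-12}\operatorname{disc}(p).$$

**Theorem (2.2)** *There are ternary forms $\ell,a_1,\dots,a_5$ of degrees $1,2,4,4,4,4$ such that $f=D'(\ell,a)$ defines an irreducible curve $C\subset\mathbf P^2$ of degree $28$ with only nodes and cusps, and the fundamental group of the Milnor fiber of $f$ is a subgroup of finite index in $\widetilde{Sp}$. In particular, $\pi_1(\mathbf P^2-C)$ is not residually finite.*

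**Proof.** First regard $\ell$ and the $a_i$ as coordinates on $\mathbf C^6$. For general $a$ and small $\ell$, two roots of $p$ are near the roots of $z^2+a_1z+a_2$. The other three are asymptotic to $\ell^2w_i$, where the $w_i$ are the roots of $a_2w^3+a_3w^2+a_4w+a_5$. Multiplying the squared differences of the roots, we see that $D'$ is a polynomial and
$$D'(0,a)=a_2^2\,(a_1^2-4a_2)\operatorname{disc}(a_2w^3+a_3w^2+a_4w+a_5).$$

As $\ell$ turns once around $0$, the three small roots make two full turns, which is the braid $\gamma$. The space of monic quintics with distinct roots has fundamental group $B_5$. By Lemma 1.1, the complement of $\{D'=0\}$ in $\mathbf C^6$ has the group $\Gamma$ of Lemma 2.1.

Next we check that $D'$ is cuspidal. Where $\ell\ne0$ this is the familiar property of the discriminant: two double roots give a node, and a triple root gives a cusp. By the formula for $D'(0,a)$, the only other possible singular locus of codimension two is $\ell=a_2=0$.

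To examine it, put $a_2=\ell u$. As $\ell\to0$, one root of $p$ tends to $-a_1$. Two roots are asymptotic to $\ell$ times the roots of $a_1v^2+uv+a_3$, and two to $\ell^2$ times the roots of $a_3w^2+a_4w+a_5$. Therefore
$$D'\equiv a_1^2a_3^2\,(a_4^2-4a_3a_5)\,(a_2^2-4a_1a_3\ell^2)\pmod{(\ell,a_2)^3}.$$
So the transversal singularity at a general point of this locus is a node.

The polynomial $D'$ is weighted homogeneous of degree $28$ for the weights $1,2,4,4,4,4$, as one sees by giving $z$ weight $2$. Introduce new variables $u_i$ and $c_{ij}$, for $1\le i\le3$ and $1\le j\le5$, and substitute
$$a_1=\sum_i c_{i1}u_i,\qquad a_j=\sum_i c_{ij}u_i^3\quad(j\ge2).$$
This gives a homogeneous polynomial $g(\ell,u,c)$ of degree $28$.

Off the subspace $u=0$, which has codimension three, the map $(\ell,u,c)\mapsto(u,\ell,a)$ is a bundle of affine spaces over $(\mathbf C^3-0)\times\mathbf C^6$. (This is the device of Fernández de Bobadilla used in [11] for the $D(q,p)$ singularities.) Hence $g$ is cuspidal, and its complement has fundamental group $\Gamma$. By homogeneity, this is also its local group.

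Let $f$ be the restriction of $g$ to a general subspace of dimension three. Lemmas 1.2 and 2.1 give the assertions about $C$ and the Milnor fiber. Finally, the Milnor fiber $\{f=1\}$ is a $28$-sheeted cover of $\mathbf P^2-C$, and subgroups of residually finite groups are residually finite. ∎

## 3. Subgroups of the fundamental group of a Milnor fiber

We now replace the quintics by divisors on a family of curves, and we begin with a single curve.

Let $C$ be a smooth projective curve of genus $g\ge1$, and let $L$ be a line bundle of degree $d\ge4g+4$. Let $F\subset C^d$ be the set of tuples $(y_1,\dots,y_d)$ with $\sum y_i\in|L|$ and at least $2g-1$ distinct entries.

No nonzero holomorphic one-form vanishes at $2g-1$ points. So the Abel–Jacobi map of $C^d$ is a submersion along $F$, and $F$ is smooth of dimension $d-g$. It is connected, because the monodromy of the hyperplane sections of a curve is the full symmetric group ([1], Chapter III, §1).

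The next lemma is a weak form of a theorem of Dolgachev–Libgober [6] and Shimada [22]. We give a proof because our $L$ need not be general. Related groups occur for Galois closures of generic projections [18].

We use Nori's lemma ([20], Lemma 1.5). It says that a dominant morphism $X\to Y$ of smooth connected varieties is a fiber bundle over a nonempty Zariski open set. If, moreover, the general fiber $X_y$ is connected and every fiber contains a point at which the morphism is a submersion, then
$$\pi_1(X_y)\to\pi_1(X)\to\pi_1(Y)\to1$$
is exact.

**Lemma (3.1)** *The homomorphism $\pi_1(F)\to\pi_1(C)^d$ has central kernel. Its image projects onto the product of any $d-2g-1$ of the factors.*

**Proof.** Consider the projection $F\to C^m$ to $m\le d-2g-1$ factors. The bundle $L'=L(-y_1-\dots-y_m)$ is always very ample. So the general fiber is connected, for the same reason as $F$. A reduced divisor in $|L'|$ gives a point of the fiber at which the projection is a submersion. Thus Nori's lemma applies, and it gives the second assertion.

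Now take $m=2$, and let $K$ be the kernel of $\pi_1(F)\to\pi_1(C)^2$. For a line $\Lambda\subset|L(-y_1-y_2)|$, put
$$T_\Lambda=\{(y_1,y_2,y_3,\dots,y_d):y_3+\dots+y_d\in\Lambda\}.$$
A general line carries the fundamental group of a projective hypersurface complement. So for general $\Lambda$ the curve $T_\Lambda$ is connected. If $(y_1,y_2)$ is also general, this curve carries the fundamental group of the fiber, and hence carries $K$.

Fix a point $(y,y)$ of the diagonal and a general line $\Lambda_0\subset|L(-2y)|$. This linear system has dimension $d-2-g$, while its divisors supported at fewer than $2g-1$ points form a set of dimension at most $2g-2$. So $\Lambda_0$ misses that set, and the compact curve $T_0=T_{\Lambda_0}$ lies in $F$.

Choose a neighborhood of $T_0$ in $F$ which deformation retracts to $T_0$. It contains $T_\Lambda$ for all $(y_1,y_2,\Lambda)$ near $(y,y,\Lambda_0)$. Thus $K$ is contained in the image of $\pi_1(T_0,t_0)$, where we take $t_0\in T_0$ to have $d-1$ distinct entries. The transposition $(12)$ fixes $T_0$ pointwise, so it acts trivially on $K$.

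Let $P$ be the group of all lifts of elements of $S_d$ to the universal cover of $F$. Let $\tau\in P$ be the lift of $(12)$ fixing a point over $t_0$. We have shown that $\tau$ centralizes $K$.

Over the set of reduced divisors in $|L|$, the universal cover of $F$ is a connected Galois cover with group $P$. The discriminant in $|L|$ is irreducible, and $\tau$ is the image of a meridian. So the conjugates of $\tau$ generate $P$.

The kernel of $\pi_1(F)\to\pi_1(C)^d$ lies in $K$ and is normal in $P$. It is therefore centralized by every conjugate of $\tau$, hence by $P$. ∎

Next we put a given finitely presented group $G$ into a family of curves. Kapovich and Kollár [15] proved that there is an isolated three-dimensional complex singularity whose link has fundamental group $G$. Isolated singularities are algebraic [2]. After compactifying and resolving elsewhere, we may assume that it is the only possible singular point $o$ of an irreducible projective threefold $X\subset\mathbf P^N$.

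Let $h_0,h_1,h_2$ be forms of the same large degree $m$, general subject to $h_1(o)=h_2(o)=0$. For $b\in\mathbf C^2$, put
$$C_b=\{x\in X:h_1=b_1h_0,\ h_2=b_2h_0\}.$$
Call a point of $C_b$ *regular* if it is not $o$ and the scheme $C_b$ is a smooth curve there. From now on, $B\subset\mathbf C^2$ is a sufficiently small ball about $0$. Set
$$\mathcal C^\circ=\{(x,b):b\in B,\ x\text{ is a regular point of }C_b\},\qquad Q=\pi_1(\mathcal C^\circ).$$

**Lemma (3.2)** *For $b\in B$, the curve $C_b$ is irreducible and has finitely many non-regular points. Those other than $o$ are plane curve singularities of multiplicity two. The general $C_b$ is smooth of positive genus. The group $G$ embeds in $Q$.*

**Proof.** Take a resolution of $X$ on which the maximal ideal of $o$ defines a divisor $E$, and let $H$ be the hyperplane class. For large $m$, the system $|mH-E|$ is big and has no base points. By Bertini's theorem, $C_0$ is irreducible and regular away from $o$. By adjunction, its normalization has canonical degree
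$$(K+2(mH-E))\cdot(mH-E)^2,$$
where $K$ is the canonical class of the resolution. This is positive for large $m$.

Let $\mathbf B$ be a small Milnor ball about $o$ for both $X$ and $C_0$. The part $S$ of $C_0$ outside the interior of $\mathbf B$ is then a compact connected surface of positive genus, with boundary. Let $\mathcal C\to B$ be the family of all the $C_b$. Its part outside the interior of $\mathbf B$ is a trivial bundle $S\times B$. Its part inside $\mathbf B$ is identified with a neighborhood $X'$ of $o$ in $X\cap\mathbf B$.

Every component of $C_b$ is projective of positive dimension, so it leaves $\mathbf B$. Since $S$ is connected, $C_b$ is irreducible and generically regular. The general $C_b$ is smooth by Bertini's theorem, and it contains a copy of $S$.

For a map from a smooth threefold to $\mathbf C^2$, having rank zero is a condition of codimension six on jets. Having rank one and a fiber of multiplicity at least three is a condition of codimension five. So the general map $(h_1/h_0,h_2/h_0)$ has no such points on $X'-o$. This proves the assertion about multiplicities.

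The non-regular points form a set of codimension at least two in the manifold $\mathcal C-o$, so $Q=\pi_1(\mathcal C-o)$. Since $X'$ lies between two Milnor neighborhoods of $o$, there are homomorphisms
$$G\to\pi_1(X'-o)\to G$$
whose composite is the identity.

Embed $G$ as the zeroth factor of $G^+=G^{\mathbf Z}\rtimes\mathbf Z$, where $G^{\mathbf Z}$ is the full product. Every $a\in G$ is a commutator in $G^+$, namely that of $(\dots,1,1,a,a,\dots)$ with the shift.

Consider the resulting map $X'-o\to K(G^+,1)$. The product of the images of the boundary loops of $S$ is a commutator. As $S$ has positive genus, the map extends over $S\times B$. We obtain a homomorphism $Q\to G^+$ whose composite with $G\to Q$ is injective. ∎

Let $W$ be the space of forms of a large degree $k\ge3$ on $\mathbf P^N$. We choose $k$ so that, for general $b$, the space $W$ maps onto $H^0(C_b,\mathcal O(k))$, and $d=\deg\mathcal O(k)|_{C_b}$ is at least $4g+4$. Here $g$ is the genus of the general $C_b$.

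In $B\times\mathbf PW$, consider the pairs $(b,s)$ such that $s$ vanishes on $C_b$ only at regular points. Among them:

- $U$ is the set where there are $d$ simple zeros;
- $\Delta$ is the set where there is one double zero and the other zeros are simple.

Since $k\ge3$, the forms separate subschemes of length at most four. So when the multiple zeros of $s$ have total multiplicity at most four, the coefficients of the Weierstrass polynomials at these zeros are part of a local coordinate system. In particular, $\Delta$ is a smooth hypersurface in the open set $U\cup\Delta$.

Marking the double zero identifies $\Delta$ with the complement of a proper analytic subset of a projective bundle over $\mathcal C^\circ$. So $\Delta$ is connected. Let $\sigma\in\pi_1(U)$ be a meridian of $\Delta$, and let $\overline\Pi$ be the quotient of $\pi_1(U)$ by the normal closure of $\sigma^2$.

Recall that $G$ is *superperfect* if $H_1(G)=H_2(G)=0$. Then $H^2(G,A)=0$ for every trivial module $A$, so homomorphisms out of $G$ lift through central extensions.

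**Proposition (3.3)** *If $G$ is superperfect, then $G$ embeds in $\overline\Pi$.*

**Proof.** Let $Y$ be the space of pairs $(b,s)\in U\cup\Delta$ together with an ordering $y_1,\dots,y_d$ of the zeros. It is a connected manifold, and it is an $S_d$-cover of $U\cup\Delta$, branched to order two along $\Delta$. Therefore
$$\pi_1(Y)=\ker(\overline\Pi\to S_d).$$
It is enough to embed $G$ in $\pi_1(Y)$.

Choose $s_0$ with $(0,s_0)\in U$. Since $B$ is small, $B\times\{s_0\}\subset U$. The ordered zeros of $s_0$ give a section of $Y\to B$, and sections $y_i(b)$ of $\mathcal C^\circ\to B$. We use these as base points.

Let $B^*$ be the complement in $B$ of an algebraic curve, chosen so that the families $Y$ and $\mathcal C^\circ$ are fiber bundles over $B^*$, with $C_b$ smooth and $W\to H^0(C_b,\mathcal O(k))$ onto. Fix $b\in B^*$, and put $\pi^{(i)}=\pi_1(C_b,y_i(b))$ and $\pi=\pi^{(1)}$.

The sections give compatible monodromy actions of $\pi_1(B^*)$ on $\pi_1(Y_b)$ and on each $\pi^{(i)}$. The section of $Y$ extends over the ball $B$. Hence the homomorphism $\pi_1(Y_b)\to\pi_1(Y)$ is invariant under monodromy.

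Let $R\subset\pi$ be the normal subgroup generated by the elements $a^{-1}\beta(a)$, for $a\in\pi$ and $\beta\in\pi_1(B^*)$. We claim that $Q=\pi/R$. Indeed, the part of $\mathcal C^\circ$ over $B^*$ has group $\pi\rtimes\pi_1(B^*)$. All fibers of the submersion $\mathcal C^\circ\to B$ are connected. So over each component of $B-B^*$ there is a single irreducible divisor, and it has a meridian in the section $y_1$. Restoring these divisors kills exactly the normal closure of $\pi_1(B^*)$, which proves the claim.

Let $F$ be the variety of Lemma 3.1 for $C_b$ and $\mathcal O(k)$. The fiber $Y_b$ is a bundle of affine spaces over the set of tuples in $F$ with at least $d-1$ distinct entries. By Riemann–Roch, the complement of that set has codimension two. Thus $\pi_1(Y_b)=\pi_1(F)$.

Let $Z$ and $P$ be the kernel and image of $\pi_1(Y_b)\to\prod_i\pi^{(i)}$. Let $H$ and $Z'$ be the images of $\pi_1(Y_b)$ and $Z$ in $\pi_1(Y)$. By Lemma 3.1, $Z'$ is central in $H$. We have homomorphisms
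$$P\xrightarrow{\ \psi\ }H/Z'\longrightarrow Q,$$
where $\psi$ is invariant under monodromy, and the second map is induced by $y_1:Y\to\mathcal C^\circ$.

We now use a familiar commutator argument for subgroups of direct products. Choose disjoint subsets $I,J\subset\{2,\dots,d\}$, each with $2g+1$ elements. Let $a,a'\in\pi$. By Lemma 3.1, there is an $x\in P$ with first coordinate $a$ which is trivial outside $\{1\}\cup I$. Likewise there is an $x'\in P$ with first coordinate $a'$ which is trivial outside $\{1\}\cup J$. Then
$$[x,x']=([a,a'],1,\dots,1).$$
So $P$ contains $[\pi,\pi]$, placed in the first factor.

For $\beta\in\pi_1(B^*)$, the element $x^{-1}\beta(x)$ is also trivial outside $\{1\}\cup I$, and $\psi$ kills it. Hence $\psi$ kills
$$[x^{-1}\beta(x),x']=([a^{-1}\beta(a),a'],1,\dots,1).$$
The kernel of $\psi$ on $[\pi,\pi]$ is normal in $\pi$, because $P$ projects onto $\pi$. It therefore contains $[R,\pi]$. We obtain homomorphisms
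$$[\pi,\pi]/[R,\pi]\longrightarrow H/Z'\longrightarrow Q=\pi/R$$
whose composite is the natural map.

The group on the left is a central extension of $[Q,Q]$. By Lemma 3.2, the perfect group $G$ is a subgroup of $[Q,Q]$. As $G$ is superperfect, this inclusion lifts to the group on the left. So $G$ embeds in $H/Z'$. Lifting once more, $G$ embeds in $H\subset\pi_1(Y)$. ∎

The group $\overline\Pi$ is only an orbifold fundamental group. Lemma 1.1 lets us pass from it to the complement of a hypersurface.

**Theorem (3.4)** *For every finitely presented group $G$ there is a polynomial $f:(\mathbf C^3,0)\to(\mathbf C,0)$ such that $G$ embeds in the fundamental group of the Milnor fiber of $f$. The germ $f$ can be taken reduced and irreducible, with only transversal nodes and cusps away from the origin.*

**Proof.** Every finitely presented group embeds in a finitely presented acyclic group [3]. So we may assume that $G$ is superperfect, and use the constructions above.

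Consider the pairs $(b,s)\in\mathbf C^2\times W$ such that $s$ has a multiple zero on $C_b$ or vanishes at a non-regular point. They form an algebraic set. Let $D(b,s)$ be a reduced equation of its part of codimension one. It is homogeneous in $s$.

No fiber over $B$ lies in $\{D=0\}$, because of $s_0$. Over $B^*$, the fibers of $\{D=0\}$ are the irreducible discriminants of the curves $C_b$. Hence, over $B$, the hypersurface $\{D=0\}$ is the closure of the cone over $\Delta$, and it is irreducible.

Let $\Pi$ be the fundamental group of its complement in $B\times W$. Then $\Pi$ has abelianization $\mathbf Z$. Up to a subset of codimension two, this complement is a $\mathbf C^*$-bundle over $U$, so $\Pi$ is a central extension of $\pi_1(U)$. We also write $\sigma$ for a meridian in $\Pi$.

We check that $D$ is cuspidal over $B$. Over $B^*$, Riemann–Roch shows that, outside codimension three, the multiple zeros have one of the forms $2y$, $2y+2y'$ or $3y$. The Weierstrass coordinates show that these give, respectively, a smooth point, a transversal node and a transversal cusp.

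Over $B-B^*$, it is enough to take $b\ne0$ and a general point of a component of the fiber of $\{D=0\}$, since the remaining points have codimension at least three. At such a point, either $(b,s)$ lies over $\Delta$, or $s$ is a general form vanishing at a non-regular point $x$. In the second case, Lemma 3.2 shows that the zero scheme of $s$ on $C_b$ has length two at $x$, and it is reduced elsewhere. The incidence variety
$$\{(x,b,s):x\in C_b,\ s(x)=0\}$$
is smooth at this point, and its projection to $B\times W$ has local degree two. So the projection is a fold, and its branch locus $\{D=0\}$ is smooth. Thus $D$ is cuspidal.

Now choose a point $q\in X$ at which $h_0=h_1=h_2=0$. It is a regular point of every $C_b$. In an affine chart, $h_0,h_1,h_2$ are local coordinates on $X$ at $q$, and $z=h_0$ is a local coordinate on each $C_b$. Expand
$$s|_{C_b}=x_0+x_1z+\cdots.$$
Then $x_0=s(q)$ and $x_1=(\partial_0s+b_1\partial_1s+b_2\partial_2s)(q)$. So $b,x_0,x_1$ extend to a polynomial coordinate system $(b,x_0,x_1,x')$ on $\mathbf C^2\times W$, with $x'$ linear in $s$. Apply Lemma 1.1 to the substitution
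$$x_0=\ell^2\alpha,\qquad x_1=\ell\beta,$$
leaving $x'$ unchanged. Let $D'$ be the resulting polynomial.

On $\ell=0$, the form $s$ vanishes at least twice at $q$. Outside a subset of codimension two in $\{\ell=0\}$, all zeros of $s$ are regular points, and the multiple zeros are $2q$, $2q+2y$ or $3q$. This follows from Riemann–Roch over $B^*$, and from Bertini's theorem on the other fibers, where the general form is of the first kind.

The constant and linear coefficients of the Weierstrass polynomial at $q$ have the form $\ell^2\alpha'$ and $\ell\beta'$. On $\ell=0$, the functions $\alpha'$ and $\beta'$ are unit multiples of $\alpha$ and $\beta$, with a unit independent of $\alpha$ and $\beta$. We examine the three cases.

- **The case $2q$.** Up to a unit, $D=\ell^2(\beta'^2-4\alpha')$. So $D'=\ell^{-2}D$, and its zero set is smooth here. As $\ell$ turns once around $0$, the two zeros near $q$ make one full turn. The loop $\gamma$ of Lemma 1.1 is therefore conjugate to $\sigma^2$.

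- **The case $2q+2y$.** This case has codimension one in $\{\ell=0\}$, so we may assume $\beta'^2\ne4\alpha'$. Then $D'$ is a unit times the discriminant at $y$, whose zero set is smooth.

- **The case $3q$.** Here we may likewise assume $\beta'\ne0$. The Weierstrass polynomial is $z^3+tz^2+\ell\beta'z+\ell^2\alpha'$, with $t=0$ at our point. Up to a unit, $D'\equiv-4\ell\beta'^3$ modulo $(\ell,t)^2$. Again the zero set is smooth.

Thus $D'$ is cuspidal over $B$. By Lemma 1.1, its complement over $B$ has fundamental group
$$\Gamma=\Pi/[\sigma^2,\Pi].$$

The polynomial $D'$ is weighted homogeneous of positive degree in $(\ell,\alpha,\beta,x')$, for the weights $(1,1,2,3)$. So the complement keeps its homotopy type if these variables are confined to a small ball. By the local conic structure [7], $\Gamma$ is the local group of $D'$ at the origin when $B$ is small.

The group $\Gamma$ is a central extension of $\overline\Pi$, with kernel generated by $\sigma^2$ and the class of a $\mathbf C^*$-orbit in $W$. By Proposition 3.3, the superperfect group $G$ embeds in $\overline\Pi$, hence in $\Gamma$. Being perfect, it lies in $[\Gamma,\Gamma]$. Since $\Gamma$ has abelianization $\mathbf Z$, Lemma 1.2 gives the required polynomial $f$. ∎

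Higman [13] proved that a finitely generated group embeds in a finitely presented group exactly when it is recursively presented. He also proved that one finitely presented group contains all such groups.

**Corollary (3.5)** *A finitely generated group embeds in the fundamental group of some Milnor fiber if and only if it is recursively presented. There is a single polynomial $f$, as in Theorem 3.4, whose Milnor fiber has a fundamental group containing all these groups. No algorithm decides whether a loop in this Milnor fiber is contractible.*

**Proof.** A Milnor fiber has the homotopy type of a finite complex, so the condition is necessary. For the converse, apply Theorem 3.4 to Higman's universal group. That group contains finitely presented groups with unsolvable word problem, which exist by the theorem of Novikov and Boone. So the fundamental group of the Milnor fiber has unsolvable word problem as well. ∎

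Neither the dimension nor the list of transversal types in Theorem 3.4 can be reduced. In two variables, each component of the Milnor fiber is an open Riemann surface, so its group is free. Without transversal cusps, the group is abelian [17].
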